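\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\rand}{\partial X}
\newcommand{\bs}{\mathcal{B}}
\newcommand{\SX}{\mathcal{G}}
\newcommand{\is}{\mathrm{Is}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Growth and error terms for orbit counting in Hadamard spaces]{Growth and error terms of orbit counting functions for cocompact isometry groups of Hadamard spaces}
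\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a discrete cocompact isometry group $\Gamma$ of a proper Hadamard space, with critical exponent $\delta$. We show that a ball of large radius $R$ contains at least $c\sqrt R\,\e^{\delta R}$ orbit points unless $\Gamma$ has a rank one element. So, apart from virtually cyclic groups, rank one is equivalent to purely exponential growth. For rank one groups we show that a single point with excess angle rules out both a power saving in the counting asymptotics and exponential mixing of the Bowen-Margulis measure. More precisely, the relative error reaches $\exp(-R^\beta)$ at all large scales for every $\beta>\delta_0/\delta$, where $\delta_0<\delta$ is the growth rate of saddle connections. We construct examples for which the exponent $\delta_0/\delta$ is optimal.
\end{abstract}

\maketitle

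\section{Introduction}

Throughout, $\Gamma<\is(X)$ is a discrete and cocompact group of isometries of a proper Hadamard space $(X,d)$. With two points $x,y\in X$ we associate the \emph{orbit counting function} and the \emph{Poincar\'e series}
\[
N_\Gamma(R)=\#\{\gamma\in\Gamma\colon d(x,\gamma y)\le R\},\qquad P(s)=\sum_{\gamma\in\Gamma}\e^{-s\,d(x,\gamma y)} .
\]
The abscissa of convergence $\delta$ of $P$ is the \emph{critical exponent}. It is finite and does not depend on $x$ and $y$.

Margulis \cite{Margulis} proved that
\begin{equation}\label{margulis}
N_\Gamma(R)\sim C\,\e^{\delta R}\qquad (R\to\infty)
\end{equation}
with a constant $C>0$ when $X/\Gamma$ is a closed manifold of negative curvature. Roblin \cite{Roblin} extended this to CAT$(-1)$-spaces. Building on Ricks' construction of the Bowen-Margulis measure \cite{Ricks}, Link \cite[Theorem~C]{Link} obtained \eqref{margulis} in geodesically complete Hadamard spaces for rank one groups with finite Bowen-Margulis measure and non-arithmetic length spectrum.

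We address two questions which this theorem leaves open in the cocompact case: whether a rank one element is necessary, and how small the error in \eqref{margulis} can be. The first one has the following answer.

\begin{mainA}
Let $X$ be a proper Hadamard space and $\Gamma<\is(X)$ a discrete cocompact group which is not virtually cyclic. If $\Gamma$ contains no rank one element, then there is $c>0$ such that
\[
N_\Gamma(R)\ge c\,\sqrt R\;\e^{\delta R}\qquad\text{for all large }R .
\]
Consequently the following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ contains a rank one element;
\item[(ii)] $\e^{-\delta R}N_\Gamma(R)$ is bounded above and away from zero for large $R$;
\item[(iii)] $\liminf_{R\to\infty}R^{-1/2}\e^{-\delta R}N_\Gamma(R)=0$.
\end{itemize}
\end{mainA}

The factor $\sqrt R$ is attained by lattices in $\mathbb H^2\times\RR$. The implication from (i) to (ii) is known; see Knieper \cite{Knieper} for manifolds and Yang \cite{Yang} in general. For Hadamard manifolds of rank $k$, Knieper \cite{Knieper} found the exact order $R^{(k-1)/2}\e^{\delta R}$ with the help of the rank rigidity theorem. For singular spaces rank rigidity is conjectured in \cite{BBuyalo}, and special cases are proved for instance in \cite{BBrin,CS,Stadler}. Our proof uses neither a case of this conjecture nor geodesic completeness. It can be read as a converse to Ricks' theorem that for rank one groups almost every boundary point is isolated in the Tits metric \cite[Theorem~1]{Ricks}. Together with \cite{Link,Ricks} it determines exactly when \eqref{margulis} holds in a geodesically complete space (Corollary~\ref{scope}).

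We turn to the error term. On a smooth closed surface of negative curvature, Dolgopyat's method gives exponential mixing and power saving error terms \cite{Dolgopyat,PollicottSharp}. We show that one singular point destroys both. A point $p\in X$ is a \emph{pinch point} if some geodesic line passes through $p$ with an angle larger than $\pi$ (Definition~\ref{pinchdef}). Examples are the cone points of flat or hyperbolic cone surfaces and, in a geodesically complete polyhedral complex, all vertices whose link has diameter larger than $\pi$.

Fix a finite union $\Pi$ of $\Gamma$-orbits which contains $p$. A \emph{saddle connection} is an oriented geodesic segment of positive length which meets $\Pi$ exactly in its two end points. Let $n(L)$ be the number of $\Gamma$-orbits of saddle connections of length at most $L$, and set
\[
\delta_0=\limsup_{L\to\infty}\frac{\ln n(L)}{L}.
\]

\begin{mainB}
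Let $X$ be a proper Hadamard space with a pinch point, and $\Gamma<\is(X)$ a discrete cocompact rank one group. Then $\delta_0<\delta$, and the following hold for all $x,y\in X$ and $C\in\RR$.
\begin{itemize}
\item[(a)] For every $\beta>\delta_0/\delta$ and all large $T$,
\[
\sup_{T\le R\le 4T}\bigl|\e^{-\delta R}N_\Gamma(R)-C\bigr|\ge\exp(-T^{\beta}).
\]
In particular $N_\Gamma(R)=C\e^{\delta R}+O(\e^{(\delta-\varepsilon)R})$ is false for every $\varepsilon>0$.
\item[(b)] If $n(L)=O(L^k)$, then the right-hand side in {\rm(a)} can be replaced by $\exp\bigl(-c(\ln T)^{k+1}\bigr)$ for some $c>0$.
\item[(c)] The geodesic flow is not exponentially mixing for Lipschitz functions with respect to Ricks' Bowen-Margulis measure.
\end{itemize}
\end{mainB}

For translation surfaces of genus at least two, Masur's bound \cite{Masur} allows $k=2$ in (b). Theorems A and B together show that no geodesically complete Euclidean $2$-complex has a power saving error term in \eqref{margulis} (Corollary~\ref{twocomplex}).

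The mechanism behind Theorem B is the almost periodicity of Dirichlet series. Ruelle \cite{Ruelle} and Pollicott \cite{Pollicott} used it to produce slowly mixing suspension flows with locally constant roof function; this covers trees. Colognese and Pollicott \cite{CP} counted on translation surfaces by concatenating saddle connections. What we add is an exact renewal equation in an arbitrary Hadamard space with a pinch point, and the quantitative bounds. The exponent in (a) cannot be improved:

\begin{mainC}
Let $M$ be a closed hyperbolic surface and $q\in M$. Arbitrarily close to the hyperbolic metric in the $C^\infty$-topology there is a smooth metric of negative curvature with the following property. Let $X$ be the universal cover of two copies of $M$ glued at $q$, let $\Gamma$ be the deck group, $x=y=p$ a lift of $q$, and $\Pi=\Gamma p$. Then $0<\delta_0<\delta$, and there is $C>0$ such that
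\[
N_\Gamma(R)=C\,\e^{\delta R}\bigl(1+O(\exp(-R^{\beta}))\bigr)\qquad\text{for every }\ \beta<\delta_0/\delta .
\]
\end{mainC}

In these examples the relative error therefore has the exact order $\exp(-R^{\delta_0/\delta+o(1)})$. The construction adjusts the lengths of individual geodesics, as in \cite{DJ}, and chooses them at random, as in the work on Beurling primes \cite{DMV}.

Let us also say what is not proved here. We obtain no upper bound for $N_\Gamma$ in the absence of rank one elements. We do not know whether the absence of pinch points implies a power saving. Finally, Theorem C concerns specially constructed metrics.

Section~\ref{prelim} sets up notation, and Section~\ref{rankone} states the results on rank one groups that we quote. Theorem A is proved in Section~\ref{ladders}. In Section~\ref{pinch} we derive the renewal equation, and in Section~\ref{poles} we use it to locate poles of the Poincar\'e series. Sections~\ref{error} and~\ref{mixing} contain the proof of Theorem B, and Section~\ref{examples} that of Theorem C.

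\section{Preliminaries on Hadamard spaces}\label{prelim}

Our references for this section are \cite{Ballmann} and \cite{BH}. We write $\rand$ for the geometric boundary, $[x,y]$ for the segment from $x$ to $y$, and $\sigma_{x,\xi}$ for the unit speed ray from $x\in X$ to $\xi\in\rand$.

The space of directions $\Sigma_p$ at $p\in X$ carries the Alexandrov angle as its metric. The direction at $p$ towards a point $z\in (X\cup\rand)\setminus\{p\}$ depends continuously on $z$. Two geodesics which issue from $p$ at an angle $\pi$ combine to a single geodesic.

Let $\SX$ be the space of parametrized geodesic lines, with the metric
\[
d_1(v,w)=\sup_{t\in\RR}\e^{-|t|}d\bigl(v(t),w(t)\bigr)
\]
and the geodesic flow $(g^t)$. For $v\in\SX$ we denote by $v^\pm$ its end points and by $-v$ the reversed line. We say that $v$ has \emph{zero width} if every line parallel to $v$ is a reparametrization of $v$. By \cite[Lemma~III.3.1]{Ballmann} we have:

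\begin{lemma}\label{zerowidth}
If $v\in\SX$ has zero width and $v_j\in\SX$ satisfy $v_j^\pm\to v^\pm$, then $v_j\to v$ after reparametrization.
\end{lemma}

For $\xi\in\rand$ the Busemann cocycle is
\[
\bs_\xi(x,y)=\lim_{t\to\infty}\bigl(d(x,\sigma(t))-d(y,\sigma(t))\bigr),
\]
where $\sigma$ is any ray ending at $\xi$. It is concave and $1$-Lipschitz in $y$.

Set $\angle(\xi,\zeta)=\sup_{x}\angle_x(\xi,\zeta)$. The Tits metric $\mathrm{Td}$ is the associated length metric, and $\angle=\min\{\pi,\mathrm{Td}\}$. The first variation formula and \cite[Proposition~II.9.8]{BH} give
\begin{equation}\label{slope}
\lim_{t\to\infty}\frac1t\,\bs_\xi\bigl(x,\sigma_{x,\zeta}(t)\bigr)=\cos\angle(\xi,\zeta).
\end{equation}

\begin{lemma}\label{pythagoras}
For $x,x'\in X$, $\zeta\in\rand$ and $u\ge0$ we have
\[
d\bigl(x,\sigma_{x',\zeta}(u)\bigr)^2\le d(x,x')^2+u^2+2u\,\bs_\zeta(x,x').
\]
\end{lemma}
\begin{proof}
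By the CAT$(0)$-inequality the function $\varphi(u)=d(x,\sigma_{x',\zeta}(u))^2-u^2$ is convex. Since $d(x,\sigma_{x',\zeta}(u))=u+\bs_\zeta(x,x')+o(1)$, the quotient $\varphi(u)/u$ tends to $2\bs_\zeta(x,x')$. Hence $\varphi(u)\le\varphi(0)+2u\,\bs_\zeta(x,x')$.
\end{proof}

\section{Rank one groups and conformal densities}\label{rankone}

An isometry has \emph{rank one} if it translates a geodesic line which bounds no flat half-plane. Such an isometry is contracting \cite[Theorem~5.4]{BF}. A discrete cocompact group is a \emph{rank one group} if it contains a rank one element and is not virtually cyclic. In this case $\delta>0$. We fix a point $o\in X$ and quote three results on discrete cocompact groups.

\begin{theorem}[\cite{BBuyalo}, \cite{PS}]\label{titsdiam}
If $\Gamma$ contains no rank one element, then $\rand$ has finite diameter in the Tits metric.
\end{theorem}

\begin{theorem}[{\cite[Section~III.3]{Ballmann}, \cite[Theorem~1.1]{Hamenstaedt}}]\label{density}
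A rank one group $\Gamma$ acts minimally on $\rand$. The pairs of end points of axes of its rank one elements are dense in $\rand\times\rand$.
\end{theorem}

Passing to high powers, we see that for a rank one group and any $\xi,\eta\in\rand$,
\begin{equation}\label{dual}
\text{there are }\gamma_j\in\Gamma\text{ with }\ \gamma_jo\to\xi\ \text{ and }\ \gamma_j^{-1}o\to\eta .
\end{equation}

\begin{theorem}[{\cite[Theorems~B and~C]{Yang}}]\label{yang}
Let $\Gamma$ be a rank one group.
\begin{itemize}
\item[(a)] The function $\e^{-\delta R}N_\Gamma(R)$ is bounded above and away from zero for large $R$.
\item[(b)] There is $\varepsilon>0$ with the following property. For $g\in\Gamma$ let $V_g$ be the set of $\gamma\in\Gamma$ such that for no $t\in\Gamma$ the segment $[o,\gamma o]$ passes within distance $\varepsilon$ of both $to$ and $tgo$. Then $\sum_{\gamma\in V_g}\e^{-s\,d(o,\gamma o)}$ converges for some $s<\delta$.
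\end{itemize}
\end{theorem}

For every infinite $\Gamma$, Patterson's construction \cite{Patterson} (see \cite[Section~2]{Ricks}) gives finite non-zero measures $(\mu_z)_{z\in X}$ on $\rand$ with
\[
\gamma_*\mu_z=\mu_{\gamma z},\qquad \frac{\mathrm{d}\mu_{z'}}{\mathrm{d}\mu_z}(\xi)=\e^{\delta\bs_\xi(z,z')} .
\]
We normalize so that $\mu_o(\rand)=1$. Then $\int\e^{\delta\bs_\xi(o,\gamma o)}\d\mu_o(\xi)=1$ for all $\gamma\in\Gamma$, and therefore
\begin{equation}\label{markov}
\mu_o\{\xi\colon\bs_\xi(o,\gamma o)\ge t\}\le\e^{-\delta t}\qquad(t\in\RR).
\end{equation}

\section{Ladders and the growth of orbits}\label{ladders}

In this section $\Gamma$ is infinite and $x=y=o$. We choose $D>0$ such that every point of $X$ is within distance $D$ of $\Gamma o$. The idea is to count chains of orbit points which approach a boundary point at almost unit speed.

\begin{definition}
Let $R\ge1$ and $m\in\mathbb N$. An \emph{$(R,m)$-ladder} for $\xi\in\rand$ is a sequence $Y_0,Y_1,\dots$ of subsets of $X$ such that
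\begin{itemize}
\item[(1)] each $Y_i$ consists of $m$ points at mutual distances larger than $2D$;
\item[(2)] $d(z,z')\le R+1$ for all $z\in Y_i$ and $z'\in Y_{i+1}$;
\item[(3)] $\bs_\xi(o,z)-iR$ is bounded below, uniformly in $i$ and $z\in Y_i$.
\end{itemize}
\end{definition}

\begin{proposition}\label{laddercount}
If every $\xi\in\rand$ has an $(R,m)$-ladder, then
\[
N_\Gamma(R+1+2D)\ge m\,\e^{\delta R}.
\]
\end{proposition}
\begin{proof}
For $T,j\in\mathbb N$ consider the tuples $(\gamma_0,\dots,\gamma_j)\in\Gamma^{j+1}$ with
\[
d(o,\gamma_0o)\le T\quad\text{and}\quad d(\gamma_{i-1}o,\gamma_io)\le R+1+2D\quad(1\le i\le j).
\]
There are $N_\Gamma(T)\,N_\Gamma(R+1+2D)^j$ of them. Let $k_{T,j}(\xi)$ be the number of these tuples with $\bs_\xi(o,\gamma_jo)\ge jR-T$. By \eqref{markov},
\begin{equation}\label{chains}
\int k_{T,j}\d\mu_o\le N_\Gamma(T)\,N_\Gamma(R+1+2D)^j\,\e^{-\delta(jR-T)} .
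\end{equation}

Given $\xi$, replace each point of its ladder by an orbit point at distance at most $D$. By (1), different points of $Y_i$ give different group elements. By (2) and (3) there is $T$ with $k_{T,j}(\xi)\ge m^j$ for all $j$. So the Borel sets
\[
Z_T=\{\xi\colon k_{T,j}(\xi)\ge m^j\ \text{for all }j\}
\]
cover $\rand$, and one of them has positive measure. For this $T$ the left-hand side of \eqref{chains} is at least $\mu_o(Z_T)\,m^j$. Take $j$-th roots and let $j\to\infty$.
\end{proof}

Ladders arise from pairs of orthogonal boundary points; no exact flat is needed.

\begin{lemma}\label{ladderexists}
Let $\xi,\zeta\in\rand$ with $\angle(\xi,\zeta)=\pi/2$. Then for every $R\ge1$ the point $\xi$ has an $(R,m)$-ladder with $m=\lfloor\sqrt R/(3D)\rfloor+1$.
\end{lemma}
\begin{proof}
Put $\sigma=\sigma_{o,\xi}$ and $z(t,s)=\sigma_{\sigma(t),\zeta}(s)$. The function $s\mapsto\bs_\xi(o,z(t,s))$ is concave, and its asymptotic slope is zero by \eqref{slope}. Hence it is non-decreasing, so
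\begin{equation}\label{ahead}
\bs_\xi(o,z(t,s))\ge t .
\end{equation}
Likewise $t\mapsto\bs_\zeta(o,\sigma(t))$ is concave with asymptotic slope zero. So there is $T$ such that $|\bs_\zeta(\sigma(t),\sigma(t+R))|\le1/2$ for all $t\ge T$.

Let $t\ge T$ and $0\le s\le s'\le\sqrt R$. The points $z(t,s)$ and $z(t+R,s)$ lie on asymptotic rays, so their distance is at most $R$. The value of $\bs_\zeta$ on this pair equals its value on $(\sigma(t),\sigma(t+R))$. Lemma~\ref{pythagoras} with $u=s'-s$ gives
\[
d\bigl(z(t,s),z(t+R,s')\bigr)^2\le R^2+R+\sqrt R\le(R+1)^2 .
\]
The same bound holds with $s$ and $s'$ exchanged. Together with \eqref{ahead} this shows that the sets $Y_i=\{z(T+iR,3Dl)\colon 0\le l<m\}$ form a ladder.
\end{proof}

\begin{proof}[Proof of Theorem A]
A change of $x$ and $y$ shifts $R$ by a bounded amount, so we may take $x=y=o$. Suppose that $\Gamma$ has no rank one element, and let $\xi\in\rand$.

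Being unbounded and cocompact, $X$ contains a geodesic line. One of its end points is at Tits distance at least $\pi/2$ from $\xi$, and this distance is finite by Theorem~\ref{titsdiam}. As $\mathrm{Td}$ is a length metric, there is $\zeta$ with $\angle(\xi,\zeta)=\pi/2$. Lemma~\ref{ladderexists} and Proposition~\ref{laddercount} yield
\[
N_\Gamma(R+1+2D)\ge\frac{\sqrt R}{3D}\,\e^{\delta R}\qquad\text{for all }R\ge1 .
\]
This proves the lower bound, and with it that (iii) implies (i). By Theorem~\ref{yang}(a), (i) implies (ii), which trivially implies (iii).
\end{proof}

\begin{remark}
Suppose that every $\xi\in\rand$ lies in the boundary of a $k$-flat. Take for $Y_i$ a maximal $3D$-separated set in a $(k-1)$-ball of radius $\sqrt R/2$ in this flat, orthogonal to the direction of $\xi$, and move it by $R$ towards $\xi$ at each step. Proposition~\ref{laddercount} then gives $N_\Gamma(R)\ge c\,R^{(k-1)/2}\e^{\delta R}$, which is Knieper's lower bound.
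\end{remark}

\begin{corollary}\label{scope}
Let $X$ be geodesically complete and $\Gamma$ not virtually cyclic. Then \eqref{margulis} holds with some $C>0$ if and only if $\Gamma$ contains a rank one element and $X$ is not a tree with all edge lengths in a discrete subgroup of $\RR$.
\end{corollary}
\begin{proof}
Under the two conditions the Bowen-Margulis measure is finite and the length spectrum is non-arithmetic \cite[Theorems~4 and~5]{Ricks}. So \eqref{margulis} follows from \cite[Theorem~C]{Link}.

Without a rank one element, \eqref{margulis} contradicts Theorem A. In a tree with edge lengths in $c\ZZ$ the numbers $d(x,\gamma y)$ lie in finitely many cosets of $c\ZZ$. Then $N_\Gamma$ is constant on arbitrarily distant intervals of a fixed length, which excludes \eqref{margulis} because $\delta>0$.
\end{proof}

\section{Pinch points and passages}\label{pinch}

\begin{definition}\label{pinchdef}
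A point $p\in X$ is a \emph{pinch point} if there are $v\in\SX$ with $v(0)=p$ and open neighborhoods $U,W\subset\Sigma_p$ of the directions towards $v^-$ and $v^+$ such that every direction in $U$ makes the angle $\pi$ with every direction in $W$.
\end{definition}

If $X$ is geodesically complete, this holds whenever $\Sigma_p$ has diameter larger than $\pi$ in its length metric, and in particular whenever $\Sigma_p$ is disconnected.

From here until the end of Section~\ref{mixing}, $\Gamma$ is a cocompact rank one group and $p,v,U,W$ are as in the definition. We take $o=p$. Let $K$ be the finite subgroup of $\Gamma$ which fixes $p$ and the two directions of $v$ at $p$. We shrink $U$ and $W$ to small balls around these directions. Then both are $K$-invariant, and
\begin{equation}\label{onecoset}
(\gamma U\times\gamma W)\cap(U\times W)=\emptyset\qquad\text{if }\gamma p=p\text{ and }\gamma\notin K .
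\end{equation}

\begin{definition}
An oriented geodesic has a \emph{passage} at the coset $gK$ if $gp$ is one of its interior points, its backward direction at $gp$ lies in $gU$, and its forward direction lies in $gW$. A geodesic without passages is called \emph{free}.
\end{definition}

By \eqref{onecoset}, each point of a geodesic carries at most one passage.

\begin{lemma}\label{passage}
\begin{itemize}
\item[(a)] A geodesic which arrives at $gp$ through $gU$ and one which leaves $gp$ through $gW$ combine to a geodesic.
\item[(b)] If geodesics $w_j$ converge to a line with a passage at $gK$, then $w_j$ has a passage at $gK$ for large $j$.
\item[(c)] A line with a passage has zero width.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because the angle at $gp$ is $\pi$.

For (b), let the limit line pass through $gp$ at time $t$. For large $j$ the directions from $gp$ to $w_j(t-1)$ and $w_j(t+1)$ lie in $gU$ and $gW$. By (a) the segment between these two points has a passage at $gK$.

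For (c), suppose that the line bounds a flat strip. By (b), nearby lines of the strip would also contain $gp$, which is absurd.
\end{proof}

\begin{lemma}\label{axis}
Some $h\in\Gamma$ has an axis $a$ through $p$ such that both $a$ and $-a$ have a passage.
\end{lemma}
\begin{proof}
By \eqref{dual} with $\xi=\eta=v^+$ there is $k\in\Gamma$ such that the directions from $p$ to $kp$ and to $k^{-1}p$ both lie in $W$. Concatenate the ray from $v^-$ to $p$, the segment $[p,kp]$ and the ray from $kp$ to $kv^-$. By Lemma~\ref{passage}(a) the result is a line $v'$. It has a passage at $K$, and $-v'$ has a passage at $kK$.

In particular $v'$ has zero width. By Theorem~\ref{density} and Lemma~\ref{zerowidth} it is a limit of axes, and Lemma~\ref{passage}(b) finishes the proof.
\end{proof}

\begin{proposition}\label{gap}
For all $z,z'\in X$ the series $\sum\e^{-s\,d(z,\gamma z')}$, taken over those $\gamma\in\Gamma$ for which $[z,\gamma z']$ is free, converges for some $s<\delta$. In particular $\delta_0<\delta$.
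\end{proposition}
\begin{proof}
Let $h$ and $a$ be as in Lemma~\ref{axis}, and let $\varepsilon$ be as in Theorem~\ref{yang}(b). Put $c=\varepsilon+d(z,p)+d(z',p)$.

We claim that for some $j$, every segment passing within distance $c$ of both $h^{-j}p$ and $h^jp$ has a passage. Otherwise there is a free segment of this kind for every $j$. By convexity a subsequence converges to a line at bounded distance from $a$. Since $a$ has zero width, this line is $a$ or $-a$. This contradicts Lemma~\ref{passage}(b).

Now suppose that $[p,\gamma p]$ passes within $\varepsilon$ of $tp$ and $th^{2j}p$. By convexity $[z,\gamma z']$ passes within $c$ of these two points, so it is not free. Hence the series runs over a subset of $V_{h^{2j}}$, and Theorem~\ref{yang}(b) applies.

Saddle connections are free because $\Gamma p\subset\Pi$. As $\Pi$ consists of finitely many orbits, $\delta_0<\delta$.
\end{proof}

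We now cut every orbit segment at its passages. Define four Dirichlet series, each summed over the $\gamma\in\Gamma$ for which the indicated segment is free and satisfies the stated condition:
\[
\begin{array}{ll}
F(s)=\sum\e^{-s\,d(x,\gamma y)}, & [x,\gamma y]\ \text{arbitrary};\\[1mm]
A(s)=\sum\e^{-s\,d(x,\gamma p)}, & [x,\gamma p]\ \text{arrives through }\gamma U;\\[1mm]
B(s)=\sum\e^{-s\,d(p,\gamma y)}, & [p,\gamma y]\ \text{leaves through }W;\\[1mm]
E(s)=\sum\e^{-s\,d(p,\gamma p)}, & [p,\gamma p]\ \text{leaves through }W\text{ and arrives through }\gamma U .
\end{array}
\]
In the last three cases the segment is understood to have positive length. By Proposition~\ref{gap}, all four series converge on a half-plane which contains $\delta$ in its interior.

\begin{proposition}[Renewal equation]\label{renewal}
The series $A$ and $B$ are non-zero, $E(\delta)=|K|$, and for $\Re s>\delta$ we have
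\[
P(s)=F(s)+\frac{A(s)B(s)}{|K|-E(s)} .
\]
\end{proposition}
\begin{proof}
Suppose that $[x,\gamma y]$ has exactly the passages $g_1K,\dots,g_jK$, in this order, with $j\ge1$. Then
\[
\gamma=g_1\cdot(g_1^{-1}g_2)\cdots(g_{j-1}^{-1}g_j)\cdot(g_j^{-1}\gamma).
\]
The first factor occurs in $A$, the last one in $B$, and the others in $E$. The corresponding lengths add up to $d(x,\gamma y)$. There are $|K|^j$ choices for the representatives $g_i$.

Conversely, by Lemma~\ref{passage}(a) every product of this form gives a geodesic with exactly $j$ passages. Hence for real $s$,
\[
P(s)=F(s)+\sum_{j\ge1}|K|^{-j}A(s)E(s)^{j-1}B(s).
\]
The left-hand side is finite for $s>\delta$ and infinite for $s<\delta$, while $F,A,B,E$ are finite near $\delta$. So $A$ and $B$ are non-zero, and $E(\delta)=|K|$ by continuity. Summing the geometric series gives the formula.
\end{proof}

\section{Poles of the Poincar\'e series}\label{poles}

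Proposition~\ref{renewal} continues $P$ meromorphically across the line $\Re s=\delta$. We show that the pole at $\delta$ recurs just to the left of this line, at controlled heights.

Let $\mathcal S$ be the set of $\Gamma$-orbits of saddle connections, and let $\ell(e)$ be the length of $e\in\mathcal S$. Put
\[
\tau(\sigma,b)=\sum_{e\in\mathcal S}\e^{-\sigma\ell(e)}\bigl|\e^{-ib\ell(e)}-1\bigr|,\qquad
\theta(L)=\e^{-\delta L}+\sum_{\ell(e)>L}\e^{-\delta\ell(e)} .
\]

\begin{lemma}\label{marking}
There are $\sigma_1<\delta$ and $C_1>0$ such that for $\Re s\ge\sigma_1$ and $b\in\RR$,
\[
|E(s+ib)-E(s)|\le C_1\,\tau(\Re s,b).
\]
\end{lemma}
\begin{proof}
The points of $\Pi$ cut each segment $[p,\gamma p]$ occurring in $E$ into saddle connections $e_1,\dots,e_j$, and
\[
\bigl|\e^{-ib\,d(p,\gamma p)}-1\bigr|\le\sum_{l=1}^j\bigl|\e^{-ib\ell(e_l)}-1\bigr| .
\]
So it suffices to bound a sum over pairs consisting of an element $\gamma$ and one piece of its segment.

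Such a pair is determined by three data: a point $q\in\Pi$ with $[p,q]$ free, a saddle connection $[q,q']$, and an element $\gamma$ with $[q',\gamma p]$ free. The three lengths add up to $d(p,\gamma p)$.

By Proposition~\ref{gap}, the sums over the first and the third datum are bounded for $\Re s\ge\sigma_1$, if $\sigma_1$ is close enough to $\delta$. The bound is uniform in $q'$ since $\Pi/\Gamma$ is finite. The sum over the second datum is at most $\tau(\Re s,b)$ times the order of the stabilizer of $q$.
\end{proof}

\begin{proposition}\label{zeros}
Let $D_1,D_2$ be non-zero Dirichlet series with non-negative coefficients which converge at some real $s<\delta$. Then there are $0<r<\min\{1,\delta/4\}$ and $c_2,C_2,L_0>0$ with the following property. For every $L\ge L_0$ there are an integer $b$ and $z_b\in\CC$ with
\[
1\le b\le\exp\bigl(C_2\,L\,n(L)\bigr),\qquad |z_b|\le C_2\,\theta(L),
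\]
such that for $|z|\le2r$ and $l=1,2$,
\[
c_2|z-z_b|\le\bigl||K|-E(\delta+ib+z)\bigr|\le C_2|z-z_b|,\qquad c_2\le|D_l(\delta+ib+z)|\le C_2 .
\]
The number $r$ may be taken arbitrarily small.
\end{proposition}
\begin{proof}
Write $\varphi_b(z)=|K|-E(\delta+ib+z)$. Then $\varphi_0(0)=0$ and $\lambda:=\varphi_0'(0)>0$. Choose $r$ so small that $\delta-3r>\max\{\sigma_1,\delta_0\}$, that $E,D_1,D_2$ converge at $\delta-3r$, and that for $|z|\le2r$,
\[
|\varphi_0'(z)-\lambda|\le\lambda/4,\qquad|D_l(\delta+z)|\ge D_l(\delta)/2 .
\]
Choose a finite set $\Lambda$ of exponents of $D_1$ and $D_2$ such that the remaining terms of $D_l(\delta-2r)$ sum to less than $D_l(\delta)/16$.

Put $Q=\lceil\e^{\delta L}\rceil$. Dirichlet's theorem on simultaneous approximation gives an integer $1\le b\le Q^{n(L)+|\Lambda|}$ with
\[
|\e^{-ib\ell}-1|\le2\pi/Q
\]
for all $\ell\in\Lambda$ and all $\ell=\ell(e)\le L$. For large $L$ we have $n(L)\ge1$, so $b$ satisfies the required bound. Moreover $|D_l(\delta+ib+z)-D_l(\delta+z)|\le D_l(\delta)/4$ for $|z|\le 2r$, which gives the estimates for $D_l$.

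By the choice of $b$ we have $\tau(\delta-3r,b)\to0$ as $L\to\infty$, and $\tau(\delta,b)=O(\theta(L))$. By Lemma~\ref{marking}, $\varphi_b\to\varphi_0$ uniformly on $|z|\le3r$, and $|\varphi_b(0)|=O(\theta(L))$. So for large $L$ we have $|\varphi_b'-\lambda|\le\lambda/2$ on the disc $|z|\le2r$. By Rouch\'e's theorem $\varphi_b$ has a zero $z_b$ in this disc. Integration of the derivative gives
\[
\tfrac\lambda2\,|z-z_b|\le|\varphi_b(z)|\le\tfrac{3\lambda}2\,|z-z_b| .
\]
For $z=0$ this shows $|z_b|=O(\theta(L))$.
\end{proof}

\section{Lower bounds for the error term}\label{error}

Fix $C\in\RR$ and write $\Delta(R)=\e^{-\delta R}N_\Gamma(R)-C$. We isolate the contribution of a single pole by means of a Gaussian window.

\begin{theorem}\label{omega}
There are $c_3,C_3,L_1>0$ such that for all $L\ge L_1$ and $T\ge1$,
\[
\sup_{T/2\le R\le2T}|\Delta(R)|\ge c_3\exp\bigl(-C_3(L\,n(L)+T\,\theta(L))\bigr)-C_3\,\e^{-c_3T}.
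\]
\end{theorem}
\begin{proof}
Apply Proposition~\ref{zeros} to $A$ and $B$, with $r$ so small that $F$ converges at $\delta-2r$. Put $a=r^2/8$, and take $L$ so large that $|z_b|\le a/2$. All implied constants below are independent of $L$ and $T$. Consider
\[
I=\frac1{2\pi i}\int_{\Re z=a}\frac{P(\delta+ib+z)}{\delta+ib+z}\,\exp\Bigl(Tz+\frac{Tz^2}2\Bigr)\d z .
\]

\emph{Upper bound.} For $\Re s>\delta$ we have $P(s)/s=\int_0^\infty N_\Gamma(R)\e^{-sR}\d R$. Exchanging the two integrals gives
\[
I=\int_0^\infty\bigl(C+\Delta(R)\bigr)\,\e^{-ibR}\,\frac{\e^{-(R-T)^2/2T}}{\sqrt{2\pi T}}\d R .
\]
The function $\Delta$ is bounded by Theorem~\ref{yang}(a). The Gaussian has mass $O(\e^{-T/8})$ outside $[T/2,2T]$. Its Fourier transform at $b$ has modulus $\e^{-b^2T/2}\le\e^{-T/2}$. Hence
\begin{equation}\label{upperI}
|I|\le\sup_{T/2\le R\le2T}|\Delta(R)|+O(\e^{-T/8}).
\end{equation}

\emph{Lower bound.} Replace the part $|\Im z|\le r$ of the path of integration by the other three sides of the rectangle $\{|\Re z|\le a,\ |\Im z|\le r\}$. By Propositions~\ref{renewal} and~\ref{zeros} we cross exactly one pole, namely $z_b$. It is simple, and the residue of $P(\delta+ib+z)$ there has modulus bounded away from zero.

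On the three new sides $P(\delta+ib+z)$ is bounded by the same two propositions. On the rest of the path it is bounded by $P(\delta+a)$. Moreover $|\delta+ib+z|\ge\delta/2$ along the whole path. On the left side of the rectangle
\[
\Re(z+z^2/2)\le-a/2 ,
\]
and on all other parts of the new path $|\Im z|\ge r$ and
\[
\Re(z+z^2/2)\le a+a^2/2-(\Im z)^2/2\le-(\Im z)^2/4 .
\]
So the integral over the new path is $O(\e^{-aT/2})$, and for some $c>0$,
\[
|I|\ge c\,b^{-1}\exp(-2T|z_b|)-O(\e^{-aT/2}).
\]
Combine this with \eqref{upperI} and the bounds for $b$ and $z_b$.
\end{proof}

\begin{proof}[Proof of Theorem B (a) and (b)]
The inequality $\delta_0<\delta$ is part of Proposition~\ref{gap}.

For (a) we may assume $\beta<1$. Choose $\delta'$ with $\delta_0<\delta'<\beta\delta$, and put $L=(\ln T)/\delta$. Then $n(L)=O(\e^{\delta'L})$ and $\theta(L)=O(\e^{(\delta'-\delta)L})$, so
\[
L\,n(L)+T\,\theta(L)=O\bigl(T^{\delta'/\delta}\ln T\bigr)=o(T^\beta).
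\]
For (b) put $L=(2\ln T)/\delta$. Then $L\,n(L)=O((\ln T)^{k+1})$ and $T\,\theta(L)\to0$.

In both cases the claim follows from Theorem~\ref{omega}, after replacing $T$ by $2T$.
\end{proof}

\begin{corollary}\label{twocomplex}
Let $X$ be a locally finite, geodesically complete, piecewise Euclidean CAT$(0)$-complex of dimension two, and $\Gamma$ a discrete cocompact group of automorphisms. Then there are no $C\in\RR$ and $\varepsilon>0$ with $N_\Gamma(R)=C\e^{\delta R}+O(\e^{(\delta-\varepsilon)R})$.
\end{corollary}
\begin{proof}
If $\Gamma$ is virtually cyclic or has no rank one element, then $\e^{-\delta R}N_\Gamma(R)$ is unbounded, trivially in the first case and by Theorem A in the second. So let $\Gamma$ be a rank one group.

If $X$ had no pinch point, then every edge would lie in at least two faces, and every vertex link would be connected of diameter $\pi$. Such a complex is a Euclidean building \cite{BBrin,CL}, so every geodesic would lie in a flat plane. This is impossible, and Theorem B applies.
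\end{proof}

\section{Slow mixing of Ricks' measure}\label{mixing}

We recall from \cite{Ricks} and \cite[Sections~4 and~7]{Link} that Ricks' Bowen-Margulis measure $m_\Gamma$ is induced by a $\Gamma$-invariant measure $m$ on $\SX$. On lines of zero width, described by their end points and a time parameter, it is given by
\[
\mathrm{d}m=\e^{\delta(\bs_\xi(p,z)+\bs_\eta(p,z))}\d\mu_p(\xi)\d\mu_p(\eta)\d t,
\]
where $z$ is any point of the line. The density equals $1$ on lines through $p$. By minimality, $\mu_p$ has full support.

\begin{proof}[Proof of Theorem B (c)]
Let $10\varepsilon$ be the least distance between distinct points of $\Gamma p$. Choose Lipschitz functions $\alpha,\omega\colon X\to[0,1]$ which are positive at $v(-\varepsilon)$ and $v(\varepsilon)$ respectively. We require their supports to be compact and to consist of points whose directions from $p$ lie in $U$ and $W$ respectively.

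For $0<\rho<\varepsilon$ let $\chi(t)=\max\{0,\rho-|t|\}$. The zeros of $\hat\chi(z)=\int\chi(t)\e^{-zt}\d t$ are the points $2\pi ij/\rho$ with $j\in\ZZ\setminus\{0\}$. We choose $\rho$ such that none of them is among the countably many zeros of $|K|-E(\delta+z)$.

If $w\in\SX$ has a passage at $K$ at time $t$, put
\[
f(w)=\chi(t)\,\alpha\bigl(w(t-\varepsilon)\bigr)\,\omega\bigl(w(t+\varepsilon)\bigr),
\]
and put $f(w)=0$ otherwise. The lines with a passage at $K$ form an open set by Lemma~\ref{passage}(b). On this set $f$ is locally Lipschitz and has compact support, so $f$ is Lipschitz on $\SX$. The sum $\bar f$ of its $\Gamma$-translates is a Lipschitz function on $\Gamma\backslash\SX$. Its correlation function is
\[
\kappa(t)=\int\bar f\cdot(\bar f\circ g^t)\d m_\Gamma=\sum_{\gamma\in\Gamma}\int f(w)\,f(\gamma^{-1}g^tw)\d m(w).
\]

Let $t>2\rho$. The term of $\gamma$ vanishes unless $[p,\gamma p]$ leaves through $W$ and arrives through $\gamma U$. For such $\gamma$ write $d_\gamma=d(p,\gamma p)$. Let $\omega_\gamma$ be the value of $\omega$ at distance $\varepsilon$ from $p$ along $[p,\gamma p]$, and $\alpha_\gamma$ the value of $\alpha$ at distance $\varepsilon$ from $p$ along $[p,\gamma^{-1}p]$.

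By Lemma~\ref{passage}(a), the lines with passages at $K$ and $\gamma K$ arise by extending $[p,\gamma p]$ independently by a ray through $U$ and a ray through $\gamma W$. On their forward end points we have $\mathrm{d}\mu_p=\e^{-\delta d_\gamma}\d\mu_{\gamma p}$. Hence
\[
\kappa(t)=c_4\sum_\gamma\omega_\gamma\,\alpha_\gamma\,\e^{-\delta d_\gamma}\,(\chi*\chi)(t-d_\gamma),
\]
where
\[
c_4=\int\alpha\bigl(\sigma_{p,\xi}(\varepsilon)\bigr)\d\mu_p(\xi)\cdot\int\omega\bigl(\sigma_{p,\xi}(\varepsilon)\bigr)\d\mu_p(\xi)>0 .
\]

Let $E_\omega$, $E_\alpha$ and $E_{\omega\alpha}$ be the series $E$ with the weights $\omega_\gamma$, $\alpha_\gamma$ and $\omega_\gamma\alpha_\gamma$ inserted. Cut $[p,\gamma p]$ at its passages as in Proposition~\ref{renewal}. The weight $\omega_\gamma$ depends only on the first factor and $\alpha_\gamma$ only on the last one. So for $\Re z>0$ and $s=\delta+z$,
\begin{equation}\label{laplace}
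\int_{2\rho}^\infty\kappa(t)\,\e^{-zt}\d t=c_4\,\hat\chi(z)^2\Bigl(E_{\omega\alpha}(s)+\frac{E_\omega(s)E_\alpha(s)}{|K|-E(s)}\Bigr).
\end{equation}

By \eqref{dual} applied to $(v^+,v^-)$, some $\gamma$ has $\omega_\gamma\alpha_\gamma>0$. Hence $E_\omega$ and $E_\alpha$ are non-zero. By Proposition~\ref{zeros} the right-hand side of \eqref{laplace} has poles $ib+z_b$ with $b\ge1$ and $|z_b|$ arbitrarily small. If $\kappa(t)$ converged exponentially fast to a constant, the left-hand side would extend to a half-plane $\Re z>-\varepsilon'$ with no pole other than $0$. This is a contradiction.
\end{proof}

\section{Examples with optimal error term}\label{examples}

Let $g$ be a metric of negative curvature on $M$, and $G=\pi_1(M,q)$. For $\gamma\in G\setminus\{1\}$ let $\ell(\gamma)$ be the length of the geodesic loop in the class $\gamma$. By \cite{Margulis} the number of loops of length at most $L$ is comparable to $\e^{hL}$, where $h>0$ is the volume entropy of $g$.

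The space $X$ in Theorem C is a proper, geodesically complete Hadamard space, $p$ is a pinch point, and $\Gamma=G*G$ is a rank one group. Lengths add along reduced words. Therefore
\begin{equation}\label{freeproduct}
P(s)=\frac{1+H(s)}{1-H(s)},\qquad\text{where}\quad H(s)=\sum_{\gamma\ne1}\e^{-s\ell(\gamma)} .
\end{equation}
As $H$ diverges at $h$, we have $\delta>h$ and $H(\delta)=1$. We look for a metric for which the phases $b\,\ell(\gamma)$ are never much better aligned than Dirichlet's theorem forces them to be.

\begin{proposition}\label{construction}
Arbitrarily $C^\infty$-close to the hyperbolic metric $g_0$ there is a smooth metric $g$ for which $\delta_0=h$ and, for every $\nu>\delta/h-1$ and all large $b$,
\begin{equation}\label{nonresonant}
\sum_{\gamma\ne1}\e^{-\delta\ell(\gamma)}\bigl(1-\cos b\ell(\gamma)\bigr)\ge(\ln b)^{-\nu}.
\end{equation}
\end{proposition}
\begin{proof}
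Put $L_j=(j+j_0)^2$ with $j_0$ large. We construct metrics $g_j$ inductively, each by multiplying its predecessor by small conformal bumps. All of them will be $C^2$-close to $g_0$, with curvature in $[-2,-1/2]$. We fix $r_0>0$ such that $10r_0$ is less than their injectivity radii, and all of them will agree with $g_0$ on the ball $B(q,r_0/2)$. The letter $C$ denotes constants which depend only on $(M,g_0)$.

Suppose that $g_{j-1}$ has been constructed, together with finite families $\mathcal C_1,\dots,\mathcal C_{j-1}$ of loops at $q$ which are geodesics of $g_{j-1}$. Write $L=L_j$. Call a geodesic loop of $g_{j-1}$ \emph{clear} if it has length at most $L$ and meets $B(q,\e^{-L^2})$ only in an initial and a terminal subarc. Let $\mathcal C_j$ be the set of clear loops which do not belong to an earlier family, taken up to orientation. Put $N_j=\#\mathcal C_j$ and $\mathcal C=\mathcal C_1\cup\dots\cup\mathcal C_j$. Every loop in $\mathcal C$ meets $B(q,\e^{-L^2})$ only in its two end arcs.

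\smallskip
\emph{Step 1: Room for the perturbation.} For $\gamma\in\mathcal C_j$ let $a_\gamma$ be the subarc with parameters in $[r_0,2r_0]$. Suppose that a unit tangent vector of $a_\gamma$ is within $\e^{-L^3}$ of a unit tangent vector of some $\gamma'\in\mathcal C$, with either orientation.

The two geodesics then stay within $\e^{CL-L^3}$ of each other for time $L+2$ in both directions. When one of them reaches $q$, the other one is in $B(q,\e^{-L^2})$, and so it is on the corresponding end arc. Thus the two loops are homotopic. Hence $\gamma'=\gamma$, and the two parameters nearly agree.

Set aside the initial part of $\gamma$ of length $3r_0$, and cut the rest of the loops in $\mathcal C$ into at most $\e^{CL}$ arcs of length at most $r_0$. By the previous paragraph none of these arcs is $\e^{-L^3}$-tangent to $a_\gamma$. So the points of $a_\gamma$ within distance $10\e^{-L^4}$ of one such arc form a set of length at most $C\e^{L^3-L^4}$.

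The bumps of an earlier stage $i$ lie in at most $\e^{CL_i}$ balls of radius $2\e^{-L_i^4}$. The points of $a_\gamma$ within distance $10\e^{-L^4}$ of these balls form a set of length at most $C\sum_i\e^{CL_i-L_i^4}$.

For large $j_0$ all these sets together do not cover $a_\gamma$. So there is $z_\gamma\in a_\gamma$ such that the ball $B(z_\gamma,10\e^{-L^4})$ meets the loops of $\mathcal C$ in a single subarc of $\gamma$, and $g_{j-1}=g_0$ on this ball.

\smallskip
\emph{Step 2: The perturbation.} Fix an even smooth function $\psi\ge0$ with support in $[-1,1]$, with $\psi(0)=1$ and $\int\psi=1$. Put $\rho=\e^{-L^4}$, and let $(t,u)$ be Fermi coordinates along $\gamma$ centered at $z_\gamma$. Given $t_\gamma\in[0,\e^{-L^6}]$, multiply the metric near $z_\gamma$ by
\[
\Bigl(1+\frac{t_\gamma}{\rho}\,\psi(t/\rho)\,\psi(u/\rho)\Bigr)^2 .
\]
Doing this for all $\gamma\in\mathcal C_j$ defines $g_j$; the supports are pairwise disjoint.

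The normal derivative of the factor vanishes along $\gamma$. So all loops of $\mathcal C$ remain geodesics. The length of $\gamma\in\mathcal C_j$ increases by exactly $t_\gamma$, and the lengths in the earlier families do not change. Later stages do not alter these loops or their lengths.

The $C^k$-norm of $g_j-g_{j-1}$ is at most $C_k\,\e^{(k+1)L^4-L^6}$. Hence the $g_j$ converge in $C^\infty$ to a metric $g$, which tends to $g_0$ as $j_0\to\infty$.

\smallskip
\emph{Step 3: The choice of the $t_\gamma$.} We claim that they can be chosen such that
\begin{equation}\label{spread}
\sum_{\gamma\in\mathcal C_j}\bigl(1-\cos b\ell(\gamma)\bigr)\ge\frac{N_j}4\qquad\text{whenever}\quad\e^{L^7}\le b\le\e^{N_j/100}.
\end{equation}
We may assume $N_j\ge100L^7$. Take the $t_\gamma$ independent and uniformly distributed.

For fixed $b$ in the given range, the summands lie in $[0,2]$ and have mean at least $9/10$. By Hoeffding's inequality the sum is less than $N_j/2$ with probability at most $\e^{-0.08N_j}$. Moreover the sum is $N_j(L+1)$-Lipschitz in $b$. So it suffices to control a net of spacing $1/(4L+4)$, which has at most $5(L+1)\e^{N_j/100}$ points. The union bound proves the claim.

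\smallskip
\emph{Step 4: The size of $N_j$.} For loops of length about $L_j$, the lengths with respect to $g_{j-1}$ and $g$ differ by at most $1$. Let $h$ be the entropy of $g$. Then the number of $g_{j-1}$-loops of length at most $L=L_j$ is comparable to $\e^{hL}$.

Consider such a loop which is not clear. Up to orientation, its lift passes within $\e^{-L^2}$ of another lift $q'$ of $q$ during the first half of its course. It then stays within distance $1$ of the ray through $q'$ up to time $L$. So each $q'$ accounts for at most $CL$ loops, and only $O(L\e^{hL/2})$ loops are not clear.

The earlier families contain $O(\e^{hL_{j-1}})$ loops, and $L_j-L_{j-1}\to\infty$. Hence $N_j$ is comparable to $\e^{hL_j}$ for large $j$. Clear loops lift to saddle connections, and every saddle connection projects to a loop in one copy of $M$. Since $L_{j+1}/L_j\to1$, we get $\delta_0=h$.

Finally, given a large $b$, let $j$ be minimal with $N_j\ge100\ln b$. Then $hL_j=(1+o(1))\ln\ln b$, and in particular $\e^{L_j^7}\le b$. By \eqref{spread} the left-hand side of \eqref{nonresonant} is at least
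\[
\tfrac14N_j\,\e^{-\delta(L_j+1)}=(\ln b)^{1-\delta/h+o(1)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $g$ be as in Proposition~\ref{construction}, and fix $\nu>\delta/h-1$. The left-hand side of \eqref{nonresonant} equals $\Re\bigl(1-H(\delta+ib)\bigr)$. It is positive for every $b\ne0$, since otherwise it would vanish at all multiples of $b$ as well.

The derivative $H'$ is bounded on $\Re s\ge(\delta+h)/2$, and $|H(s)|\le H(\Re s)<1$ for $\Re s>\delta$. So by \eqref{freeproduct} there is $c>0$ such that in the region
\[
\Re s\ge\delta-c\,\bigl(\ln(2+|\Im s|)\bigr)^{-\nu}
\]
the only singularity of $P$ is a simple pole at $\delta$, and $P(s)=O\bigl((\ln(2+|\Im s|))^\nu\bigr)$ for $|\Im s|\ge1$. We take $c$ so small that the region lies in $\Re s>h$. Let $C\delta>0$ be the residue at $\delta$.

In Perron's formula
\[
\int_0^RN_\Gamma(t)\d t=\frac1{2\pi i}\int_{\Re s=\delta+1}P(s)\,\frac{\e^{sR}}{s^2}\d s
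\]
we move the path to the boundary of the region and split it at $\ln(2+|\Im s|)=R^{1/(1+\nu)}$. This gives
\[
\int_0^RN_\Gamma(t)\d t=\frac C\delta\,\e^{\delta R}\bigl(1+O(\eta^2)\bigr),\qquad\eta=\exp\bigl(-c'R^{1/(1+\nu)}\bigr),
\]
for some $c'>0$. As $N_\Gamma$ is non-decreasing, $N_\Gamma(R)$ lies between its averages over $[R-\eta,R]$ and $[R,R+\eta]$. Hence $N_\Gamma(R)=C\e^{\delta R}(1+O(\eta))$. The exponent $1/(1+\nu)$ can be taken arbitrarily close to $h/\delta=\delta_0/\delta$.
\end{proof}

\end{document}
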